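\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{exmp}{Example}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\CP}{{\mathbb C}P}
\newcommand{\RP}{{\mathbb R}P}
\DeclareMathOperator{\ks}{ks}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Pin}{Pin}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\SO}{SO}

\begin{document}

\title[Stabilisation, bordism and exotic diffeomorphisms]
{Stabilisation, bordism and exotic diffeomorphisms of 4--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Homeomorphic oriented smooth 4--manifolds become diffeomorphic once enough copies of
$S^2\times S^2$ have been added. M.~Kreck and F.~Quinn proved the analogue for isotopies in
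the simply connected case: a diffeomorphism which is topologically isotopic to the identity
is stably smoothly isotopic to it. We show that this fails for general oriented
4--manifolds, already when the fundamental group $\pi$ has order two. The diffeomorphisms
which stay exotic form a quotient of $H_2(\pi;\Z_2)$. This quotient is zero if the universal
covering is not spin, and it is the whole group for a large class of spin manifolds. In
contrast, we prove that topologically isotopic surfaces in a closed oriented 4--manifold
always become smoothly isotopic after stabilisation.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Much of the difference between smooth and topological 4--manifolds disappears when a manifold
$X$ is replaced by its stabilisation $X_k=X\# k(S^2\times S^2)$. The prototype of such
statements was found by C.\,T.\,C.~Wall~\cite{Wa2} for simply connected manifolds and proved in
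general by R.~Gompf~\cite{Go1}.

\begin{thm}[Wall, Gompf]\label{wg}
If the closed, connected and oriented smooth 4--manifolds $X$ and $X'$ are homeomorphic, then
$X_k$ and $X'_k$ are diffeomorphic for some $k$.
\end{thm}

One can ask the same question about maps. A diffeomorphism is called exotic if it is
topologically, but not smoothly, isotopic to the identity. The first examples are due to
D.~Ruberman~\cite{Ru}. Another one is the Dehn twist along the neck of $K3\# K3$, by a theorem
of P.~Kronheimer and T.~Mrowka~\cite{KM}. To {\em stabilise} an orientation preserving
diffeomorphism of $X$, make it the identity on a ball by a smooth isotopy and extend it by the
identity over $X\#(S^2\times S^2)$. We say that it is {\em stably smoothly isotopic to the
identity} if finitely many such steps, for some choice of the isotopies, lead to a map which
is smoothly isotopic to the identity. J.~Lin~\cite{Li} showed that one step does not suffice
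for the Dehn twist. Nevertheless, every simply connected example dies
eventually~\cite{Kr1,Qu}; see \cite{Ga,GGHKP} for corrected proofs of Quinn's part.

\begin{thm}[Kreck, Quinn]\label{kq}
A diffeomorphism of a closed, simply connected smooth 4--manifold which is topologically
isotopic to the identity is stably smoothly isotopic to the identity.
\end{thm}

Theorem~\ref{wg} suggests that the hypothesis on the fundamental group could be dropped.
P.~Orson, M.~Powell and O.~Randal-Williams~\cite{OPR} took up this question and studied its
analogue for pseudo--isotopies. They obtained positive results for a class of fundamental
groups containing the free groups and the groups of odd order, and they found diffeomorphisms
which are topologically but not smoothly pseudo--isotopic to the identity. The question for
isotopies was left open there. Our first result answers it in the negative.

\begin{thm}\label{main}
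Let $G$ be the quotient of $S^2\times S^2$ by the free, orientation preserving involution
$(x,y)\mapsto(-x,-y)$. Then $G\# 28(S^2\times S^2)$ has a diffeomorphism $f$ which is
topologically isotopic to the identity, such that neither $f$ nor any of its iterated
stabilisations is smoothly isotopic, or even smoothly pseudo--isotopic, to the identity.
\end{thm}

Once such maps are known to exist, one would like to count them. To obtain a group, we keep a
ball fixed. By Lemma~\ref{ball} below, no example is lost in this way.

\begin{defn}
Let $X^\circ$ be the complement of an open ball in $X$. Consider the diffeomorphisms of
$X_k^\circ$ which are topologically isotopic to the identity, modulo smooth isotopy, where all
maps and isotopies are the identity near the boundary. The direct limit of these groups under
extension by the identity is denoted by $E(X)$ and called the {\em group of stably exotic
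diffeomorphisms} of $X$.
\end{defn}

\begin{thm}\label{structure}
For every closed, connected and oriented smooth 4--manifold $X$ with fundamental group $\pi$,
there is a surjective homomorphism
\[
\Phi\colon H_2(\pi;\Z_2)\longrightarrow E(X).
\]
Moreover, the following holds.
\begin{enumerate}
\item If the universal covering of $X$ is not spin, then $E(X)=0$.
\item If $X$ is spin and $H^2(\pi;\Z_2)$ is spanned by classes which are pulled back along
maps $K(\pi,1)\to S^2$, then $\Phi$ is an isomorphism.
\end{enumerate}
\end{thm}

Thus $E(X)$ is always finite, the square of an exotic diffeomorphism is always stably trivial,
and a single summand $\CP^2$ makes every exotic diffeomorphism stably trivial. The hypothesis
on $\pi$ in (2) holds if $K(\pi,1)$ can be chosen 2--dimensional. It also holds if
$H^2(\pi;\Z_2)$ is spanned by products of integral classes of degree one, since such a product
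is pulled back along a map $K(\pi,1)\to T^2\to S^2$. For instance,
\[
E(S^2\times T^2)\cong\Z_2,\qquad E(T^4)\cong(\Z_2)^6,
\]
and Theorem~\ref{main} gives $E(G)\cong\Z_2$. We do not determine the kernel of $\Phi$ for all
manifolds with spin universal covering.

There is a parallel question for topologically isotopic smooth surfaces in $X$. For simply
connected $X$, they become smoothly isotopic after stabilisation by a theorem of
D.~Galvin~\cite{Gal}, which extends work of J.\,C.~Cha and B.~Kim~\cite{CK}. Further cases, with
hypotheses on the fundamental group or on the homology class, are treated in~\cite{GOP}. We
prove in Theorem~\ref{surfaces} that no such hypothesis is needed, and in
Theorem~\ref{hyper} that the corresponding statement for hypersurfaces is false.

Our use of bordism follows, and our construction resembles, the way in which C.~Bohr~\cite{Bo} extended the Freedman--Kirby
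theorem on stably embedded spheres to arbitrary fundamental groups. He uses translates under
$\pi$ of classes in a simply connected summand to reduce Wall's self intersection number to an
element of $H_1(\pi;\Z_2)$, and he deals with what remains by bordism over $K(\pi,1)$. We
translate entire summands, by sliding them along loops. The slide of an $E_8$--summand turns
out to be smoothable precisely when the loop vanishes in $H_1(\,\cdot\,;\Z_2)$. If the loop is
also null--homotopic, the resulting diffeomorphism is topologically trivial, and bordism over
$K(\pi,1)$ can detect that it is not smoothly so. In Theorem~\ref{main}, the decisive fact is
that the $K3$ surface does not bound a $\Pin^+$--manifold. This fact also underlies Kreck's
non--orientable counterexample~\cite{Kr2} to Theorem~\ref{wg}.

Slides are studied in Section~\ref{slides}, and in Section~\ref{obstructions} we use them to
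realise all smoothing obstructions by topological isotopies. Section~\ref{bordism} contains the
bordism arguments. Theorems~\ref{main} and~\ref{structure} are proved in Section~\ref{proofs},
and submanifolds are the subject of Section~\ref{submanifolds}. The proof of
Theorem~\ref{main} does not depend on Section~\ref{obstructions}.

Unless we say otherwise, 4--manifolds are compact, connected and oriented. Self maps and
isotopies preserve the orientation and are the identity near the boundary.

\section{Sliding simply connected summands}\label{slides}

In this section we construct homeomorphisms by moving a connected summand around a loop, and we
decide when they can be smoothed. We write $\ks(Q)\in\Z_2$ for the Kirby--Siebenmann invariant
of a closed topological 4--manifold $Q$. The following classical result is our starting point.

\begin{lem}[Freedman, Perron, Quinn]\label{fpq}
Let $Q$ and $Q'$ be closed, simply connected topological 4--manifolds with $\ks(Q)=\ks(Q')$.
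Every isometry $H_2(Q;\Z)\to H_2(Q';\Z)$ is induced by a homeomorphism
$Q^\circ\to Q'^\circ$ which is the identity on the boundary sphere. This homeomorphism is
unique up to isotopy relative to the boundary.
\end{lem}

See \cite[Theorem~10.1]{FQ} for existence, \cite{Pe,Qu,GGHKP} for uniqueness, and \cite{OP} for
the version relative to the boundary. In particular, the Dehn twist along $\partial Q^\circ$ is
topologically trivial.

Let $U$ be a smooth 4--manifold, possibly with boundary, and let $B$ be a ball in its interior,
which also serves as base point. For a closed, simply connected smooth 4--manifold $N$, we form
$U\# N$ by replacing $B$ with $N^\circ$. Let $\Gamma$ be the group of topological isotopy
classes of homeomorphisms of $U\# N$.

\begin{defn}
A {\em splitting} of $N$ is a homeomorphism, relative to the boundary, from $N^\circ$ to
$B\# Q_1\#\cdots\# Q_m$. Here the {\em summands} $Q_i$ are closed, simply connected topological
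4--manifolds, attached at disjoint smooth balls $B_i\subset B$. Given $g\in\pi_1(U)$, drag
$B_i$ around a loop which represents $g$ and avoids the other balls. This yields a
diffeomorphism of $U$ which is the identity on all $B_j$. Extend it by the identity over the
$Q_j^\circ$. The resulting class
\[
s_{Q_i}(g)\in\Gamma
\]
is called the {\em slide} of $Q_i$ along $g$.
\end{defn}

If the summands and the splitting are smooth, the construction produces a diffeomorphism, which
we call a {\em smooth slide}. Several summands can be regarded as a single one by enclosing
their balls in a larger ball. By Lemma~\ref{fpq}, a splitting with summands $Q_i$ exists for
every isometry $H_2(N;\Z)\cong\bigoplus H_2(Q_i;\Z)$, provided that $\sum\ks(Q_i)=0$.

\begin{exmp}\label{pi2}
There is a decomposition
\[
\pi_2(U\# N)=\pi_2(U)\oplus\bigoplus_i\big(H_2(Q_i;\Z)\otimes\Z[\pi_1(U)]\big),
\]
as used in~\cite{Bo}. The slide $s_{Q_i}(g)$ translates the generators of the term belonging
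to $Q_i$ by $g$ and fixes the other terms. So it acts non--trivially on $\pi_2$ if $g\neq1$ and
$H_2(Q_i;\Z)\neq0$.
\end{exmp}

Two choices of $N$ will be important. Let $E_8$ be the simply connected topological manifold
whose intersection form is the negative definite even form of rank eight, and let $*\CP^2$ be
the manifold which is homotopy equivalent but not homeomorphic to $\CP^2$. Both have
Kirby--Siebenmann invariant one. We fix a splitting of
\[
N_e=28(S^2\times S^2)
\]
with summands $A_0=3(S^2\times S^2)$, three copies $A_1,A_2,A_3$ of $E_8$, and
$3\overline{E_8}\#(S^2\times S^2)$. The manifold
\[
N_o=3\CP^2\#3\overline{\CP^2}
\]
has an obvious splitting containing three copies $C_1,C_2,C_3$ of $\CP^2$. It has a second
splitting containing three copies $C_1^*,C_2^*,C_3^*$ of $*\CP^2$, with
$H_2(C_i^*;\Z)=H_2(C_i;\Z)$ and with remaining summand
$*\overline{\CP^2}\#2\overline{\CP^2}$. The aim of this section is the following statement.

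\begin{prop}\label{smoothable}
For $g\in\pi_1(U)$, the following are equivalent.
\begin{enumerate}
\item The class $[g]\in H_1(U;\Z_2)$ is zero.
\item The slide $s_{A_1}(g)$ is represented by a diffeomorphism of $U\# N_e$.
\item The slides $s_{C_1^*}(g)$ and $s_{C_1}(g)$ on $U\# N_o$ are equal.
\end{enumerate}
\end{prop}

We prepare the proof with three lemmas, in which $N$ is again arbitrary. Loops are multiplied
in the order which corresponds to the composition of maps.

\begin{lem}\label{rules}
\mbox{}
\begin{enumerate}
\item For every summand $Q$, the map $s_Q\colon\pi_1(U)\to\Gamma$ is a well defined
homomorphism.
\item The slides of two different summands $Q_1,Q_2$ of one splitting commute, and
$s_{Q_1\# Q_2}(g)=s_{Q_1}(g)s_{Q_2}(g)$.
\item The homomorphism $s_Q$ depends only on the sublattice $H_2(Q;\Z)\subset H_2(N;\Z)$ and
on $\ks(Q)$, and not otherwise on the splitting.
\end{enumerate}
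\end{lem}

\begin{proof}
By general position, the space of ordered configurations of $m$ points in the interior of $U$
has fundamental group $\pi_1(U)^m$. Up to homotopy, the space of orientation preserving
embeddings of $B_1\sqcup\dots\sqcup B_m$ fibres over it with fibre $\SO(4)^m$. Isotopy
extension defines a homomorphism from the fundamental group of this embedding space to
$\Gamma$. It sends the generators of $\pi_1(\SO(4)^m)$ to the Dehn twists along the spheres
$\partial Q_j^\circ$, which are trivial by Lemma~\ref{fpq}. So we obtain a homomorphism
$\pi_1(U)^m\to\Gamma$, whose restrictions to the factors are the slides. Dragging a ball which
encloses $B_1$ and $B_2$ along $g$ gives the element $(g,g,1,\dots,1)$. This proves (1) and (2).

For (3), we collect the other summands into one. So consider two splittings
$\theta\colon N^\circ\to B\# Q\# R$ and $\theta'\colon N^\circ\to B\# Q'\# R'$ in which $Q$ and
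$Q'$ have the same sublattice and the same Kirby--Siebenmann invariant. Then the same is true
for $R$ and $R'$. After an isotopy of $B$, both splittings use the same two balls.
Lemma~\ref{fpq} provides homeomorphisms $Q^\circ\to Q'^\circ$ and $R^\circ\to R'^\circ$ which
induce the identity on these sublattices. Together with the identity outside the two balls,
they form a homeomorphism $\psi$ which commutes with the dragging map. Since $\psi\theta$ and
$\theta'$ agree on homology, they are isotopic relative to the boundary, again by
Lemma~\ref{fpq}. Hence the two splittings define the same slide.
\end{proof}

The next identity is elementary, but it is the source of all our examples.

\begin{lem}\label{triangle}
If $Q_1,Q_2,Q_3$ are three summands of one splitting, then
\[
s_{Q_1}(h^2)=s_{Q_1\# Q_2}(h)\;s_{Q_1\# Q_3}(h)\;s_{Q_2\# Q_3}(h)^{-1}
\]
for every $h\in\pi_1(U)$.
\end{lem}

\begin{proof}
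Expand the right hand side using Lemma~\ref{rules}(2). The slides of $Q_2$ and $Q_3$ cancel.
\end{proof}

Let $\varphi\colon W\to W'$ be a homeomorphism of smooth 4--manifolds which is a diffeomorphism
near the boundary. The boundary of its mapping cylinder is smooth, and the relative
Kirby--Siebenmann class of the cylinder is Poincar\'e dual to an element
$\cs(\varphi)\in H_1(W;\Z_2)$, the {\em Casson--Sullivan invariant}; see~\cite{Gal}. It is an
isotopy invariant, vanishes for diffeomorphisms, is natural under extension by a
diffeomorphism, and satisfies $\cs(\varphi\psi)=\cs(\psi)+\psi_*^{-1}\cs(\varphi)$.

\begin{lem}\label{cs}
For every summand $Q$, we have $\cs(s_Q(g))=\ks(Q)[g]$ in $H_1(U;\Z_2)$.
\end{lem}

\begin{proof}
Let $R$ be the complementary summand and let $T$ be the mapping torus of the slide. The
Kirby--Siebenmann class of $T$ relative to its boundary is dual to the image of
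$\cs(s_Q(g))$ in $H_1(T;\Z_2)$. On the other hand, $T$ is obtained from $U\times S^1$ by
fibrewise connected sum with $Q$ along the graph of $g$ and with $R$ along a constant section.
This description gives a smooth structure outside $Q^\circ\times S^1$ and $R^\circ\times S^1$.
So the class is dual to
\[
\ks(Q)[q\times S^1]+\ks(R)[r\times S^1],
\]
where $q\in Q^\circ$ and $r\in R^\circ$. The map $T\to U\times S^1\to U$ which collapses the two
summands takes this to $\ks(Q)[g]$, and on the fibre it induces the usual identification of
first homology groups.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{smoothable}]
By Lemma~\ref{cs}, each of (2) and (3) implies (1). For the converse, note that the elements
satisfying (2) form a subgroup, and so do those satisfying (3). A group of exponent two is
abelian, so the kernel of $\pi_1(U)\to H_1(U;\Z_2)$ is generated by squares. We may therefore
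assume that $g=h^2$.

\noindent (1) $\implies$ (2): For $1\le i<j\le3$, the summand $K_{ij}=A_0\# A_i\# A_j$ is
homeomorphic to the $K3$ surface. By~\cite{Go2}, $K3\#\overline{K3}$ is diffeomorphic to
$22(S^2\times S^2)$, so $N_e$ is diffeomorphic to $K3\#\overline{K3}\#6(S^2\times S^2)$. The
orthogonal complements of $H_2(K3;\Z)$ and of $H_2(K_{ij};\Z)$ in $H_2(N_e;\Z)$ are even,
unimodular and indefinite, of rank $34$ and signature $16$. They are therefore isometric, and
some isometry of $H_2(N_e;\Z)$ carries $H_2(K3;\Z)$ to $H_2(K_{ij};\Z)$. Wall~\cite{Wa1} proved
that every isometry of this lattice is induced by a diffeomorphism of $N_e$, which we can take
to be the identity on a ball. Hence $N_e$ has a smooth splitting with a summand $K3$ whose
sublattice is $H_2(K_{ij};\Z)$. Let $\sigma_{ij}$ be a smooth slide of this summand along $h$.
By Lemma~\ref{rules}(3), it represents $s_{K_{ij}}(h)$. In the same way, $s_{A_0}(h)$ is
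represented by a smooth slide $\sigma_0$ of a smooth summand $3(S^2\times S^2)$. By
Lemmas~\ref{rules} and~\ref{triangle}, the diffeomorphism
\begin{equation}\label{word}
f_h=\sigma_{12}\,\sigma_{13}\,\sigma_{23}^{-1}\,\sigma_0^{-1}
\end{equation}
represents $s_{A_1}(h^2)$.

\noindent (1) $\implies$ (3): For $i\neq j$, the summands $C_i^*\# C_j^*$ and $C_i\# C_j$ have the
same sublattice, and both have Kirby--Siebenmann invariant zero. So their slides agree by
Lemma~\ref{rules}(3). Applying Lemma~\ref{triangle} to each of the two splittings, we find
$s_{C_1^*}(h^2)=s_{C_1}(h^2)$.
\end{proof}

\section{Smoothing obstructions of isotopies}\label{obstructions}

In this section $M$ is a smooth 4--manifold with non--empty boundary. Connected sums are formed
so close to a chosen boundary component that the maps at hand extend by the identity.

A {\em pseudo--isotopy} of $M$ is a homeomorphism $P$ of $M\times I$ which is the identity near
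$M\times0\cup\partial M\times I$ and of the form $e(P)\times\mathrm{id}$ near $M\times1$. We call
$e(P)$ the {\em end} of $P$. An {\em isotopy} is a level preserving pseudo--isotopy, and a
{\em loop} is an isotopy whose end is the identity. These maps are not assumed to be smooth, and
they are multiplied by composition.

If $e(P)$ is a diffeomorphism, then $P$ pulls back the smooth structure of $M\times I$ to one
which agrees with it near the boundary. The difference of the two structures is a class
\[
\ks(P)\in H^3(M\times I,\partial(M\times I);\Z_2)\cong H_2(M;\Z_2).
\]
Equivalently, it is the relative Kirby--Siebenmann class of $M\times I^2$, where one face carries
the pulled back structure and the rest of the boundary the given one. This is the invariant
studied in~\cite{OPR}. By smoothing theory in dimension five~\cite{KS}, it vanishes if and only
if $P$ is isotopic, relative to the whole boundary, to a smooth pseudo--isotopy. It is natural
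under conjugation by diffeomorphisms and under extension by the identity. It is additive,
because pseudo--isotopies act trivially on $H_2(M\times I;\Z_2)$.

We now show that every value of this invariant is attained by an isotopy. Let $U$ be a regular
neighbourhood of a wedge of circles in the interior of $M$, such that $\pi_1(U)\to\pi_1(M)$ is
onto and $U$ contains the ball $B$ at which connected sums are formed.

\begin{prop}\label{realisation}
Let $z\in H_2(M;\Z_2)$.
\begin{enumerate}
\item There is an isotopy $P$ of $M\# N_e$ with $\ks(P)=(z,0)$ whose end is a diffeomorphism
supported in $U\# N_e$.
\item If $z$ lies in the image of $\pi_2(M)$, then $P$ can be chosen to be a loop.
\item For every $z$, there is a loop $P$ on $M\# N_o$ with $\ks(P)=(z,y)$ for some
$y\in H_2(N_o;\Z_2)$.
\end{enumerate}
\end{prop}

The proof uses a relative form of the invariant. Suppose that $P$ is an isotopy of $M\# N$ whose
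end is supported in $U\# N$, but not necessarily smooth. Comparing the two smooth structures
relative to the part of the boundary outside $(U\# N)\times1$, we get a class
\[
\overline{\ks}(P)\in H_2(M\# N,U\# N;\Z_2)=H_2(M,U;\Z_2).
\]
It is the image of $\ks(P)$ if the end is smooth, and it vanishes if all of $P$ is supported in
$U\# N$. It is additive, since the ends act trivially on this relative group.

\begin{lem}\label{disk}
Let $Q$ be a summand of $N$ and let $d\in\pi_2(M,U)$ have boundary $g\in\pi_1(U)$. Then there is
an isotopy $P_{Q,d}$ of $M\# N$ whose end is supported in $U\# N$ and represents $s_Q(g)$ there,
such that $\overline{\ks}(P_{Q,d})=\ks(Q)[d]$.
\end{lem}

\begin{proof}
Let $R$ be the complementary summand, and let $B_Q$ and $B_R$ be the two balls. By general
position, $d$ can be pushed off $B_R$. Lifting it to the frame bundle, we obtain a smooth family
of embeddings $\iota_{u,t}\colon B_Q\to M\setminus B_R$, where $(u,t)\in I^2$. It has image in $U$
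on the side $u=1$ and equals the inclusion on the three other sides. By isotopy extension,
there are diffeomorphisms $\psi_{u,t}$ of $M$ which extend $\iota_{u,t}$, fix $B_R$, are the
identity if $u=0$ or $t=0$, and are supported in $U$ if $u=1$. The maps $\psi_{u,1}$ fix both
balls. Extending them by the identity over $Q^\circ$ and $R^\circ$ gives an isotopy $P_{Q,d}$,
with parameter $u$, whose end is as required.

Let $Z$ be obtained from $M\times I^2$ by fibrewise connected sum with $Q$ along $\iota$ and with
$R$ along $B_R$. Let $T\subset\partial Z$ be the part which arises from $U\times\partial I^2$. The
rest of $\partial Z$ inherits a smooth structure from $M\times I^2$, so $Z$ has a relative
Kirby--Siebenmann class, which is dual to an element $c\in H_2(Z,T;\Z_2)$. Collapsing the two
summands and projecting gives a map $p\colon(Z,T)\to(M,U)$.

We compute $p_*c$ in two ways. The family $\psi$ identifies $(M\# N)\times I^2$ with $Z$. Over
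the three sides on which $\iota$ is constant, $Z$ is a product with fibre $M\# N$. There the
identification is $P_{Q,d}$ on the side $t=1$ and the identity on the other two. On the side
$u=1$ it is the identity outside $U\# N$. Therefore $p_*c=\overline{\ks}(P_{Q,d})$. On the other
hand, $Z$ is smooth outside $Q^\circ\times I^2$ and $R^\circ\times I^2$. As in Lemma~\ref{cs},
this gives
\[
c=\ks(Q)[q\times I^2]+\ks(R)[r\times I^2].
\]
The map $p$ takes the first square to a representative of $d$ and the second to a point.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{realisation}]
The pair $(M,U)$ is 1--connected, so by the Hurewicz theorem some $d\in\pi_2(M,U)$ represents the
image of $z$ in $H_2(M,U;\Z_2)$. Its boundary $g$ vanishes in $H_1(U;\Z_2)$. If $z$ comes from
$\pi_2(M)$, we choose $d$ with $g=1$.

By Proposition~\ref{smoothable}, we can multiply $P_{A_1,d}$ by an isotopy supported in $U\# N_e$
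so that the end of the product $P'$ is a diffeomorphism. If $g=1$, we can arrange that it is the
identity. Lemma~\ref{disk} gives $\overline{\ks}(P')=[d]$. As $H_2(U;\Z_2)=0$, the group
$H_2(M;\Z_2)$ injects into $H_2(M,U;\Z_2)$, and so $\ks(P')=(z,y)$ for some
$y\in H_2(N_e;\Z_2)$.

To remove $y$, choose $J\in\mathrm{GL}_{28}(\Z)$ with $1+J+J^2=0$. Together with its inverse
transpose, it defines an isometry of the hyperbolic lattice $H_2(N_e;\Z)$ which satisfies the
same equation. By~\cite{Wa1}, this isometry is induced by a diffeomorphism $\rho$ supported in
$N_e^\circ$. The isotopy
\[
P=P'\cdot\rho P'\rho^{-1}\cdot\rho^2P'\rho^{-2}
\]
has $\ks(P)=(3z,0)=(z,0)$. Its end is a diffeomorphism supported in $U\# N_e$, and it is a loop
if $P'$ is. This proves (1) and (2).

For (3), Proposition~\ref{smoothable} shows that the end of $P_{C_1,d}^{-1}\,P_{C_1^*,d}$ is
isotopic to the identity within $U\# N_o$. Multiplying by a suitable isotopy supported there, we
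obtain a loop $P$. By Lemma~\ref{disk}, $\overline{\ks}(P)=(\ks(C_1)+\ks(C_1^*))[d]=[d]$, and
the assertion follows as before.
\end{proof}

To pass from smooth pseudo--isotopies to smooth isotopies, we quote the following facts about the
primary invariant of A.~Hatcher and J.~Wagoner~\cite{HW}.

\begin{lem}\label{hw}
There is a homomorphism $\Sigma$ from the group of pseudo--isotopies of $M$ to the abelian group
$\Wh_2(\pi_1(M))$ which is constant on path components, is natural under extension by the
identity along embeddings of codimension zero, and has the following properties.
\begin{enumerate}
\item {\rm(D.~Gabai~\cite{Ga})} If $P$ is smooth and $\Sigma(P)=0$, then $e(P)$ is smoothly
isotopic to the identity on $M_k$ for some $k$.
\item {\rm(O.~Singh~\cite{Si})} Every element of $\Wh_2(\pi_1(M))$ is the invariant of a smooth
pseudo--isotopy of $M_k$ for some $k$.
\end{enumerate}
\end{lem}

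The extension of $\Sigma$ to topological pseudo--isotopies of 4--manifolds is due to Galvin and
I.~Nonino~\cite{GN}. For smooth $M$ it is obtained by suspending to $M\times D^2$, where the
smooth and the topological pseudo--isotopy space have the same path components~\cite{BL}.
Naturality is thus inherited from the smooth invariant. In (1), it does not matter that we
stabilise near the boundary. Another choice changes the stabilised map by slides of the new
summands and by Dehn twists along their necks. Slides along essential loops cannot occur if both
maps are homotopic to the identity, by Example~\ref{pi2}. The twists are smoothly trivial, because
$S^2\times S^2$ has a circle action with a fixed surface.

\begin{lem}\label{criterion}
Let $P$ be a pseudo--isotopy of $M$ whose end is a diffeomorphism. If $\ks(P)=0$ and
$\Sigma(P)=0$, then $e(P)$ is smoothly isotopic to the identity on some $M_k$. The second
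condition holds for every isotopy.
\end{lem}

\begin{proof}
As $\ks(P)=0$, there is a smooth pseudo--isotopy with the same end in the path component of $P$,
and Lemma~\ref{hw}(1) applies to it. An isotopy can be deformed to the identity by running
through shorter and shorter initial parts of it, so its invariant $\Sigma$ is zero.
\end{proof}

\section{Some remarks on bordism over Eilenberg--MacLane spaces}\label{bordism}

We now turn to the two arguments by which stably exotic diffeomorphisms will be detected. The
first concerns 5--manifolds over $K(\Z_2,1)$, the second 6--manifolds over an arbitrary
$K(\pi,1)$.

\begin{defn}
A {\em twisted spin structure} on an oriented smooth manifold $W$ consists of a real line bundle
$\ell$ and a spin structure on $TW\oplus2\ell$. The bordism group of closed 5--manifolds with such
a structure is denoted by $\Omega_5$.
\end{defn}

Let $V$ be the zero set of a generic section of $\ell$. Then $\ell|_V\cong\det TV$, so $V$ inherits
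a spin structure on $TV\oplus3\det TV$, which is the same as a $\Pin^+$--structure. This defines a
homomorphism
\[
\delta\colon\Omega_5\longrightarrow\Omega_4^{\Pin^+}.
\]
The target is isomorphic to $\Z_{16}$, and the $K3$ surface represents the element
$8$; see~\cite[Section~5]{KT}. Of course $S^2\times S^2$ represents zero.

\begin{lem}\label{products}
The manifold $G_k$ has a twisted spin structure, and its line bundle is necessarily non--trivial.
With any twisted spin structure, $G_k\times S^1$ represents zero in $\Omega_5$.
\end{lem}

\begin{proof}
Projection to the first factor exhibits $G$ as the sphere bundle of $3\lambda$, where $\lambda$ is
the tautological line bundle over $\RP^2$. Let $W$ be the boundary connected sum of the disk bundle
with $k$ copies of $S^2\times D^3$, so that $\partial W=G_k$. The tangent bundle of the disk bundle
is stably $6\lambda$. Hence $W$ is orientable and $w_2(W)=w_1(\lambda)^2=w_2(2\lambda)\neq0$. Since
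$W$ has a 2--dimensional spine, the pair $(W,G_k)$ is 2--connected. So restriction to the boundary
is bijective on $H^1(\,\cdot\,;\Z_2)$ and injective on $H^2(\,\cdot\,;\Z_2)$, and the first
assertion follows. The pair $(W\times S^1,G_k\times S^1)$ is 2--connected too. Therefore every line
bundle on its boundary extends, and then so does every spin structure on the sum of the tangent
bundle and twice this line bundle.
\end{proof}

Fix a twisted spin structure on $G$. It induces one on each $G_k$, and we let $\mathcal D_k$ be the
group of diffeomorphisms of $G_k$ which preserve it up to isomorphism. This group contains every
diffeomorphism which is the identity near a loop generating $\pi_1(G_k)$. In particular, it contains
all smooth slides.

\begin{prop}\label{alpha}
There are homomorphisms $\alpha\colon\mathcal D_k\to\Omega_4^{\Pin^+}$ with the following properties.
\begin{enumerate}
\item The value of $\alpha$ is not changed by smooth pseudo--isotopy or by stabilisation.
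\item If $\sigma$ is a smooth slide of a smooth summand $Q$ along the generator of $\pi_1(G)$, then
$\alpha(\sigma)=[Q]$.
\end{enumerate}
\end{prop}

\begin{proof}
A lift of $f\in\mathcal D_k$ to an automorphism of the twisted spin structure defines such a
structure on the mapping torus $T_f$. The class $[T_f]\in\Omega_5$ is additive under composition of
lifts, as one sees from the bundle over a pair of pants with the given monodromies. Two lifts of $f$
differ by a lift of the identity, whose class is zero by Lemma~\ref{products}. So
$\alpha(f)=\delta[T_f]$ is a well defined homomorphism. A smooth pseudo--isotopy between two maps
gives a diffeomorphism between their mapping tori which is the identity on one fibre, and hence it
preserves $\alpha$.

The other assertions follow from one observation. Let $T$ be a twisted spin 5--manifold with a framed
circle $\gamma$, and let $Q$ be a closed, simply connected spin 4--manifold. Join $T\times I$ to
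$Q\times S^1\times I$ by a round handle $D^4\times S^1\times I$, attached along $\gamma$ and along
$q\times S^1$. The structure extends over this bordism. Indeed, $\ell|_\gamma$ pulls back to
$Q\times S^1$, and the relevant spin structures on $Q\times S^1$ correspond bijectively to those on
$D^4\times S^1$. So the fibrewise connected sum $T'$ of $T$ and $Q\times S^1$ along $\gamma$ satisfies
\[
\delta[T']=
\begin{cases}
\delta[T]+[Q] & \text{if $\ell|_\gamma$ is non--trivial,}\\
\delta[T] & \text{otherwise.}
\end{cases}
\]
If $f$ is the identity on a ball, the mapping torus of its stabilisation is such a sum, with $T=T_f$
and $Q=S^2\times S^2$. This completes the proof of (1).

In (2), write $G_k=X'\# Q$. The summand $Q$ is spin, because $\ell$ is trivial over it. The mapping
torus of $\sigma$ is a sum as above, where $T=X'\times S^1$ and $\gamma$ is the graph of the loop.
Give $T$ the structure which extends over $X'\times D^2$. Then $\delta[T]=0$, and $\ell|_\gamma$ is
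non--trivial by Lemma~\ref{products}. Thus $\alpha(\sigma)=[Q]$.
\end{proof}

Now let $X$ be any closed smooth 4--manifold with fundamental group $\pi$. For an isotopy $P$ of
$X_k^\circ$ with smooth end, we write
\[
\kappa(P)\in H_2(\pi;\Z_2)
\]
for the image of $\ks(P)$. The following result restricts the values of $\kappa$ on loops.

\begin{prop}\label{loops}
Suppose that $X$ is spin and that $x\in H^2(\pi;\Z)$ is the pullback of the generator along a map
$K(\pi,1)\to S^2$. Then $\langle x,\kappa(P)\rangle=0\in\Z_2$ for every loop $P$ on $X_k^\circ$.
\end{prop}

For a closed oriented topological 6--manifold $Z$ with a map $u\colon Z\to K(\pi,1)$, consider the
higher signature
\[
\sign_x(Z)=\langle\tfrac13p_1(Z)\cup u^*x,[Z]\rangle\in\Q.
\]
We use the Novikov conjecture for classes of degree two, in the following form, which is known for
all groups: the number $\sign_x(Z)$ is determined by the symmetric signature of $Z$ in $L^6(\Q\pi)$.
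Indeed, by the theorem of Mishchenko and Kasparov, the symmetric signature determines the index of
the signature operator in $K_0(C^*_{\max}\pi)\otimes\Q$; see~\cite{Ro}. This index determines the
higher signatures of degree two~\cite{CGM,HS}. The statement passes from smooth to topological
manifolds because both quantities are bordism invariants, and smooth and topological bordism agree
rationally.

\begin{lem}\label{higher}
Let $Z\to S^2$ be a topological fibre bundle with fibre $X_k$ which has a section, so that
$\pi_1(Z)=\pi$. Then $\sign_x(Z)=0$.
\end{lem}

\begin{proof}
Let $Z'$ be the pullback of $Z$ along a map $S^2\to S^2$ of degree four. The bundle map
$\varphi\colon Z'\to Z$ has degree four and induces an isomorphism of fundamental groups. The rational
Pontryagin classes of both manifolds are those of the vertical tangent bundles. So
$p_1(Z')=\varphi^*p_1(Z)$, and $\sign_x(Z')=4\sign_x(Z)$.

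The universal coverings are bundles over $S^2$ with the same fibre, and their Wang sequences show that
$\varphi$ induces a chain equivalence over $\Q\pi$. It takes the symmetric structure of $Z'$ to four
times that of $Z$. After multiplication by $\frac12$, it is therefore an equivalence of symmetric
Poincar\'e complexes over $\Q\pi$. Thus $\sign_x(Z')=\sign_x(Z)$, and both numbers vanish.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{loops}]
Extend $P$ by the identity over the missing ball, and use it as the clutching function of a bundle
$Z\to S^2$ with fibre $X_k$. The centre of the ball gives a section with trivial normal bundle. The
group $H_2(Z;\Z_2)$ is generated by this section and the homology of the fibre, so $Z$ is spin. By the
second description of $\ks(P)$, the Kirby--Siebenmann class $\ks(Z)\in H^4(Z;\Z_2)$ is dual to the
image of $\ks(P)$.

Make the map $Z\to K(\pi,1)\to S^2$ transverse to a point~\cite[Section~9.5]{FQ}. The preimage $V$ is a
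closed topological 4--manifold, possibly disconnected. It has trivial normal bundle and is therefore
spin. By the topological form of Rokhlin's theorem~\cite[Section~10.2]{FQ},
\[
\langle x,\kappa(P)\rangle=\langle\ks(Z),[V]\rangle\equiv\tfrac18\sign(V)\mod2.
\]
But $\sign(V)=\sign_x(Z)$ by the signature theorem, and this is zero by Lemma~\ref{higher}.
\end{proof}

\section{The proofs of Theorem~\ref{main} and Theorem~\ref{structure}}\label{proofs}

Both theorems now follow by combining the propositions of the preceding sections.

\begin{proof}[Proof of Theorem~\ref{main}]
Apply the construction of Section~\ref{slides} to $U=G$ and the generator $h$ of $\pi_1(G)=\Z_2$. Let
$f=f_h$ be the diffeomorphism~\eqref{word} of $G\# N_e=G_{28}$. It represents
$s_{A_1}(h^2)=s_{A_1}(1)=1$, so it is topologically isotopic to the identity. The maps $\sigma_{ij}$
are smooth slides of $K3$ surfaces along $h$, and $\sigma_0$ is a smooth slide of $3(S^2\times S^2)$.
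Proposition~\ref{alpha} therefore gives
\[
\alpha(f)=8+8-8-0=8\neq0\in\Z_{16}.
\]
By the same proposition, every iterated stabilisation of $f$ has invariant $8$, whereas a map which is
smoothly pseudo--isotopic to the identity has invariant zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{structure}]
Let $\mathcal I$ be the direct limit over $k$ of the groups of isotopies of $X_k^\circ$ with smooth end.
We have homomorphisms
\[
e\colon\mathcal I\longrightarrow E(X)\qquad\text{and}\qquad
\kappa\colon\mathcal I\longrightarrow H_2(\pi;\Z_2).
\]
The first is onto by the definition of $E(X)$. The second is onto by Proposition~\ref{realisation}(1)
and Hopf's exact sequence
\[
\pi_2(X_k^\circ)\longrightarrow H_2(X_k^\circ;\Z_2)\longrightarrow H_2(\pi;\Z_2)\longrightarrow0.
\]
Suppose that $\kappa(P)=0$. By the same sequence, $\ks(P)$ comes from $\pi_2$. So after further
stabilisation, Proposition~\ref{realisation}(2) provides a loop $P'$ with $\ks(PP')=0$. The isotopy
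$PP'$ has the same end as $P$, and Lemma~\ref{criterion} shows that $e(P)$ is trivial in $E(X)$. Hence
$e=\Phi\circ\kappa$ for a unique homomorphism $\Phi$, and $\Phi$ is onto.

The kernel of $\Phi$ consists precisely of the values of $\kappa$ on loops. Indeed, loops lie in the
kernel of $e$. Conversely, an element of this kernel becomes a loop after multiplication by a smooth
isotopy, which does not change $\kappa$.

Assume that the universal covering of $X$ is not spin, so that $X^\circ$ contains an immersed sphere on
which $w_2$ is non--zero. Sweeping a trivial circle across this sphere interchanges its two framings.
The two surgeries on the circle are therefore diffeomorphic, that is,
$X^\circ\#(S^2\times S^2)\cong X^\circ\#\CP^2\#\overline{\CP^2}$; compare~\cite{Wa1}. It follows that
$X_3^\circ\cong X^\circ\# N_o$. By Proposition~\ref{realisation}(3), every class in $H_2(\pi;\Z_2)$ is
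the value of $\kappa$ on a loop. Thus $\Phi=0$, which proves (1).

Under the hypotheses of (2), Proposition~\ref{loops} shows that the value of $\kappa$ on a loop is
annihilated by all of $H^2(\pi;\Z_2)$. So it is zero, and $\Phi$ is injective.
\end{proof}

It remains to justify the remark in the introduction that fixing a ball loses no examples. We do this
in a form which will also be useful in the next section.

\begin{lem}\label{ball}
Let $\varphi$ be a homeomorphism of a closed smooth 4--manifold $X$ which is isotopic to the identity,
and let $D\subset X$ be a smooth ball. Let $V\subset X$ be a connected open set containing $D$ and
$\varphi(D)$ such that $\pi_1(V)\to\pi_1(X)$ is onto. Then there is an isotopy supported in $V$, with
end $\psi$, such that $\psi\varphi$ is topologically isotopic to the identity relative to a
neighbourhood of $D$. If $\varphi$ is a diffeomorphism, the isotopy supported in $V$ can be chosen
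smooth.
\end{lem}

\begin{proof}
Enlarge $D$ slightly. Since $\mathrm{Top}(4)/\mathrm O(4)$ is 2--connected~\cite[Section~8.7]{FQ}, the
space of orientation preserving collared topological embeddings of $D$ into $X$ is connected and has
the same fundamental group as the oriented frame bundle. The same holds for $V$. So after an isotopy in
$V$, we can assume that $\varphi$ is the identity on $D$. An isotopy from the identity to $\varphi$ then
restricts to a loop of embeddings of $D$. By the assumption on $V$, this loop is homotopic to a smooth
loop of embeddings into $V$. Compose with a smooth isotopy in $V$ which drags $D$ around the inverse
loop. The loop of embeddings is now null--homotopic, and parametrised isotopy extension~\cite{EK}
deforms the isotopy, relative to its ends, into one which fixes $D$.
\end{proof}

\section{The case of submanifolds}\label{submanifolds}

We call two smooth submanifolds topologically, respectively smoothly, isotopic if an ambient isotopy
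of that kind carries one to the other. Stabilisations are performed away from both of them.

The diffeomorphisms of Proposition~\ref{realisation} are supported near a 1--complex and in the new
summands. So they can be kept off a surface, although their isotopies to the identity in general
cannot. This allows us to remove the smoothing obstruction of an isotopy without moving the surface.
The first step of the following proof, the correction along meridians, follows the strategy which
Galvin~\cite{Gal} used in the simply connected case.

\begin{thm}\label{surfaces}
Let $X$ be a closed, connected and oriented smooth 4--manifold, and let $F_0,F_1\subset X$ be closed
smooth surfaces, not necessarily connected or orientable. If they are topologically isotopic, then they
are smoothly isotopic in $X\# k(S^2\times S^2)$ for some $k$.
\end{thm}

\begin{proof}
Let $\varphi$ be a homeomorphism which is isotopic to the identity and carries $F_0$ to $F_1$.
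Homeomorphisms of surfaces are isotopic to diffeomorphisms, and normal bundles are unique up to
isotopy~\cite[Section~9.3]{FQ}. So we may assume that $\varphi$ maps a closed tubular neighbourhood
$\nu_0$ of $F_0$ to a tubular neighbourhood $\nu_1$ of $F_1$ and is a diffeomorphism near $\nu_0$. Remove
a ball disjoint from $\nu_0\cup\nu_1$ to obtain $M=X^\circ$. By Lemma~\ref{ball}, applied to
$V=X\setminus\nu_1$, we can assume that $\varphi$ is the end of an isotopy $P_0$ of $M$. Let $W_i$ be the
closure of $M\setminus\nu_i$. In what follows we stabilise several times near $\partial M$ without
changing the notation.

The class $\cs(\varphi|_{W_0})\in H_1(W_0;\Z_2)$ maps to $\cs(\varphi)=0$ in $H_1(M;\Z_2)$. It is therefore
represented by a product $g\in\pi_1(W_0)$ of meridians of $F_0$. Add $N_e$ and precompose $\varphi$ with
the slide $s_{A_1}(g)$, performed in $W_0$. Since $g$ is null--homotopic in $M$, the new map $\varphi$ is
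still the end of an isotopy $P_0$. By Lemma~\ref{cs}, we now have $\cs(\varphi|_{W_0})=0$.

A homeomorphism with vanishing Casson--Sullivan invariant is, after stabilisation, pseudo--isotopic to a
diffeomorphism relative to the boundary; see \cite[Section~8.6]{FQ} and~\cite{Gal}. So there is a
pseudo--isotopy $P_1$ of $W_0$ such that $\varphi\circ e(P_1)\colon W_0\to W_1$ is a diffeomorphism. By
Lemma~\ref{hw}(2), we can stabilise and multiply $P_1$ on the right by a smooth pseudo--isotopy of $W_0$ to
achieve $\Sigma(P_1)=0$. Extend $P_1$ by the identity over $\nu_0$. Then $P_0P_1$ is a pseudo--isotopy of $M$
with $\Sigma(P_0P_1)=0$, and its end is a diffeomorphism which carries $F_0$ to $F_1$.

By general position, the submanifold $U$ in Proposition~\ref{realisation} can be chosen disjoint from
$F_0$. After one more addition of $N_e$, that proposition gives an isotopy $P_2$ with
$\ks(P_2)=\ks(P_0P_1)$ whose end is a diffeomorphism fixing $F_0$. Both $\ks$ and $\Sigma$ vanish on
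$P_0P_1P_2$. Its end carries $F_0$ to $F_1$, and by Lemma~\ref{criterion} it becomes smoothly isotopic to the
identity after stabilisation.
\end{proof}

A hypersurface cannot in general be pushed off a 1--complex, and the conclusion does fail in codimension
one. Let $Y\subset G$ be the preimage of $\RP^1$ under the projection $G\to\RP^2$. It is the non--orientable
$S^2$--bundle over the circle, its complement is connected, and it is dual to $w_1(\ell)$. We form $G_{28}$ at
a ball disjoint from $Y$.

\begin{thm}\label{hyper}
Let $f$ be the diffeomorphism of $G_{28}$ from Theorem~\ref{main}. The smooth submanifolds $Y$ and $f(Y)$ are
topologically isotopic, but they do not become smoothly isotopic after any number of stabilisations.
\end{thm}

\begin{proof}
Only the second assertion needs an argument. Suppose that we stabilise at some balls disjoint from
$Y\cup f(Y)$. As the complement of $f(Y)$ is connected, we can make $f$ the identity on these balls by a smooth
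isotopy relative to $Y$, and then extend it to the stabilised manifold $G_k$. If $Y$ and $f(Y)$ were smoothly
isotopic in $G_k$, this extension would be smoothly isotopic to a diffeomorphism $f'$ with $f'(Y)=Y$. By
Proposition~\ref{alpha}, $\alpha(f')=8$.

The mapping torus $V$ of $f'|_Y$ is a hypersurface in $T_{f'}$. It is dual to a line bundle which restricts to
$\ell$ on the fibre, and so it determines a lift of $f'$ to $\ell$. The two possible lifts differ by $-1$, which
acts on $2\ell$ by a rotation. Hence both extend to automorphisms of the twisted spin structure, and
$\alpha(f')=[V]$ for some $\Pin^+$--structure on $V$.

By~\cite{KR}, the diffeotopy group of $Y$ is generated by a reflection of the base circle and the Dehn twist
along a fibre. Both preserve the fibration and are linear on the fibres. So $V$ is the sphere bundle of a vector
bundle of rank three over a surface. The disk bundle is 2--connected relative to its boundary, and therefore
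every $\Pin^+$--structure on $V$ extends over it. This gives $\alpha(f')=0$, a contradiction.
\end{proof}

\end{document}
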